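\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\Sing}{\operatorname{Sing}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[The Lin--Wang Conjecture and Weakly Harmonic Maps]{A Counterexample to the Lin--Wang Conjecture and the Generic Irregularity of Weakly Harmonic Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lin and Wang conjectured that every finite energy weakly harmonic map into a closed manifold without harmonic spheres is smooth, as is the case for stationary maps. We disprove this conjecture, and its parabolic counterpart, in every dimension $n\geq 3$. The target can be a real analytic surface whose universal cover carries a proper strictly convex function. The map is discontinuous at every point, has arbitrarily small energy, and belongs to $W^{1,p}$ for some $p>2$.

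We also show that such maps exist for most targets. On any closed manifold $N$ of dimension at least two there is a $C^1$-open and dense set of metrics for which every smooth map $\overline B_1\to N$ can be approximated in $L^2$, with fixed boundary values, by nowhere continuous weakly harmonic maps. When $N$ is simply connected this set is dense in $C^\infty$.

These results follow from one criterion on the geodesics of $N$: a moving particle can reverse its velocity with less total acceleration than it needs to stop and restart. A two-valued harmonic function turns such a trajectory into a map which absorbs more tension than it creates, and an iteration on scales then removes all of the tension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N\subseteq\R^K$ be a closed connected Riemannian manifold of dimension $d\geq2$, and let $f:B_1\subseteq\R^n\to N$ be a map of class $W^{1,2}$. Its tension field is
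\begin{equation}\label{e:tension}
\tau(f)\equiv\Delta f-A_f(\nabla f,\nabla f)\, ,
\end{equation}
where $A$ is the second fundamental form of $N$. The map is \emph{weakly harmonic} if $\tau(f)=0$ in the sense of distributions, and \emph{stationary} if it is also critical for the energy under deformations of the domain. We write $\Sing(f)$ for the set of points which have no neighborhood on which $f$ agrees almost everywhere with a continuous map.

For minimizing and stationary maps, the harmonic spheres of $N$ govern the singular set. This was established for minimizers by Schoen and Uhlenbeck \cite{SU}. For stationary maps, Evans \cite{Ev} and Bethuel \cite{Be} proved that $\mathcal H^{n-2}(\Sing f)=0$, and Lin \cite{Li} proved that $\Sing(f)$ is empty if there are no nonconstant harmonic maps $S^\ell\to N$ with $2\leq \ell\leq n-1$. Naber and Valtorta \cite{NV} made this principle quantitative. They bound $|\nabla f|$ in weak $L^3$ for minimizers, and in weak $L^{k+2}$ for stationary maps when there are no harmonic spheres of dimensions $2,\ldots,k$.

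All of these results use the monotonicity formula, which comes from stationarity. Much less is known about the equation $\tau(f)=0$ alone. Its solutions are smooth when $n=2$ by H\'elein \cite{He}, and when the image lies in a regular ball by Hildebrandt, Kaul and Widman \cite{HKW}. On the other hand, Rivi\`ere \cite{Ri} found weakly harmonic maps $B^3\to S^2$ which are discontinuous everywhere. His construction inserts dipoles, which are built from harmonic two-spheres. This suggests that harmonic spheres might be the only source of singularities even without stationarity.

\begin{conjecture}[Lin--Wang \cite{LW}]
If $N$ admits no nonconstant harmonic map $S^\ell\to N$ for $2\leq\ell\leq n-1$, then every finite energy weakly harmonic map from an $n$-manifold into $N$ is smooth. If in addition $N$ admits no quasi-harmonic spheres of dimensions $3\leq \ell\leq n$, then the same holds for weak solutions of the harmonic map heat flow.
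\end{conjecture}

Here a \emph{quasi-harmonic sphere} of dimension $\ell$ is a nonconstant smooth map $u:\R^\ell\to N$ with
\begin{equation}\label{e:quasi}
\tau(u)=\tfrac12\, x\cdot\nabla u\, ,\qquad \int|\nabla u|^2e^{-|x|^2/4}<\infty\, .
\end{equation}

Our first goal is to disprove both parts of this conjecture. Our second is to identify a different source of singularities, which is one-dimensional and is present in most targets. It is measured by the following invariant.

\begin{definition}\label{d:reversal}
Let $v\in T_yN$.
\begin{enumerate}
\item A \emph{hairpin} at $v$ is a piecewise smooth, null-homotopic loop $c:[a,b]\to N$ based at $y$. Its \emph{cost} is
\[
|\dot c(a)-v|+\int_a^b|\nabla_{\dot c}\dot c|+\sum_{a<t<b}|\dot c(t^+)-\dot c(t^-)|+|\dot c(b)+v|\, .
\]
\item The \emph{reversal cost} $\cR(v)$ is the infimum of the costs of hairpins at $v$, and $\cR(N)\equiv\sup_{|v|=1}\cR(v)$.
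\end{enumerate}
\end{definition}

Thus $\cR(v)$ is the total acceleration needed to leave $y$ with velocity $v$ and to come back with velocity $-v$. The constant loop shows that $\cR(N)\leq2$, and equality holds in a flat torus. We will see that any improvement on this trivial bound destroys regularity.

\subsection{Results for Targets without Harmonic Spheres}

We begin with the counterexample.

\begin{theorem}[Failure of the Lin--Wang Conjecture]\label{t:LW}
Let $(N,g_0)$ be closed with negative sectional curvature. Then every $C^1$-neighborhood of $g_0$ contains a real analytic metric $g$ with the following properties.
\begin{enumerate}
\item The universal cover of $(N,g)$ carries a smooth, proper, strictly convex function.
\item $(N,g)$ admits no nonconstant harmonic map from $S^\ell$ for any $\ell\geq2$, and no quasi-harmonic sphere of any dimension $\ell\geq 3$.
\item For every $n\geq3$ there are weakly harmonic maps $f:B_1\subseteq\R^n\to(N,g)$ with $\Sing(f)=B_1$. They can be chosen to have constant boundary values and arbitrarily small energy, and to lie in $W^{1,p}$ for some $p>2$.
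\end{enumerate}
\end{theorem}

\begin{remark}
The maps in (3) are time independent weak solutions of the heat flow, so both parts of the conjecture fail. By \cite{Li}, every \emph{stationary} harmonic map into the same target is smooth, whatever the dimension of the domain.
\end{remark}

\subsection{Results for General Targets}

The maps of Theorem \ref{t:LW} come from the following existence theorem.

\begin{theorem}[Nowhere Continuous Weakly Harmonic Maps]\label{t:main}
Let $n\geq3$ and assume $\cR(N)<2$. Then there exist $p(n,N)>2$ and $C(n,N)$ such that the following holds. For every smooth $f_0:\overline B_1\to N$ and every $\epsilon>0$ there is a weakly harmonic map $f:B_1\to N$ with $f-f_0\in W^{1,p}_0$ and $\Sing(f)=B_1$, which satisfies
\begin{equation}\label{e:main}
\int_{B_1}|f-f_0|^2\leq\epsilon\, ,\qquad \int_{B_1}|\nabla (f-f_0)|^2\leq C\int_{B_1}|\tau(f_0)|+\epsilon\, .
\end{equation}
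\end{theorem}

The hypothesis places no restriction on the topology of the target.

\begin{theorem}[Generic Targets]\label{t:generic}
Let $N$ be a closed connected manifold of dimension at least two, and let $\mathcal F$ be the set of smooth metrics $g$ with $\cR(N,g)<2$.
\begin{enumerate}
\item $\mathcal F$ is open and dense in the $C^1$ topology.
\item If $N$ is simply connected, then $\mathcal F$ is open and dense in the $C^\infty$ topology.
\end{enumerate}
\end{theorem}

\begin{remark}
In (1) one cannot replace $C^1$ by $C^2$, see Section \ref{s:sharp}.
\end{remark}

\begin{remark}
Jiang, Li and Yu \cite{JLY} recently constructed stationary harmonic maps with singular sets of dimension $n-2$, by adapting a smooth target metric to the map. Their targets contain harmonic two-spheres. Our maps are not stationary, and we make no progress on the codimension three conjecture, or on uniqueness of tangent maps, for stationary maps into analytic targets.
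\end{remark}

\subsection{Outline of Proofs and Techniques}

We construct smooth maps $f_k$ which converge strongly in $W^{1,p}$ while $\tau(f_k)\to0$ in $L^1$. This is the general pattern of convex integration \cite{Na,MS,DS}. Our corrections concentrate rather than oscillate.

Let $G$ be the Newton potential on $\R^n$, with $\Delta G=-\delta_0$. A nearly constant tension on a small ball can be cancelled by adding a monopole at its center, much as many small conductors produce a bulk term in the homogenization theory of Cioranescu and Murat \cite{CM}. To use this we must fill in the core of the monopole. That is, given a unit vector $v\in T_yN$, we need a smooth map $b:\R^n\to N$ which equals $\exp_y(Gv)$ near infinity. In a flat target the divergence theorem gives $\int|\tau(b)|\geq1$, and nothing is gained.

In Section \ref{s:block} we show that one can achieve $\int|\tau(b)|<1$ whenever $\cR(N)<2$. We compose a hairpin with the potential of a charged disc, continued through the disc as a two-valued harmonic function. This function is classical; see \cite{Do} for the modern theory of such functions. Each strand of the hairpin carries half of the flux, so the tension per unit flux is half the cost. The two strands have to be joined along the edge of the disc, which causes a bounded error. By attaching a long geodesic tail to the hairpin we make the flux so large that this error is negligible.

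In Section \ref{s:cell} we insert these blocks into a cube and reduce its tension by a fixed factor. We also control how the new tension is spread over scales, which yields an exponent $p>2$. Section \ref{s:main} iterates this step. The statements about target metrics are proved in Section \ref{s:targets}. The point there is that a $C^1$-small change of metric can create cheap hairpins, but cannot destroy the convexity of the hyperbolic cosine of the distance in negative curvature.

\section{Preliminaries}

\subsection{The Tension Field}

We write $\sigma=|S^{n-1}|$ and $G(x)=|x|^{2-n}/((n-2)\sigma)$. In a chart of $N$ the tension of a map $F$ is represented by
\begin{equation}\label{e:chart}
\hat\tau(F)=\Delta F+\Gamma_F(\nabla F,\nabla F)\, ,
\end{equation}
where $\Gamma$ denotes the Christoffel symbols. If $c$ is a smooth curve in $N$ and $h$ is a function, then
\begin{equation}\label{e:chain}
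\tau(c\circ h)=\Delta h\;\dot c+|\nabla h|^2\,\nabla_{\dot c}\dot c\, .
\end{equation}
Replacing $f(x)$ by $f(x/q)$ multiplies $\int|\tau(f)|$ by $q^{n-2}$ and $\int|\nabla f|^p$ by $q^{n-p}$.

Fix a small $t_0>0$ such that every $\exp_y:B_{4t_0}\subseteq T_yN\to\R^K$ is a $2$-bi-Lipschitz embedding. In these normal coordinates lines through the origin are geodesics, so
\begin{equation}\label{e:radial}
\Gamma_{tv}(v,v)=0\, .
\end{equation}

\subsection{The Reversal Cost}\label{ss:reversal}

We denote by $\gamma_v$ the geodesic with initial velocity $v$. Suppose that the unit vector $v'\in T_{y'}N$ is close to the unit vector $v\in T_yN$. Then there is a diffeomorphism $\Psi$ of $N$ with
\begin{equation}\label{e:Psi}
\Psi(\gamma_v(t))=\gamma_{v'}(t)\ \text{ for }|t|\leq t_0\, ,\qquad \Psi\to\mathrm{id}\ \text{ in $C^\infty$ as }v'\to v\, .
\end{equation}
To obtain it, cut off $\exp_{y'}\circ\, O\circ\exp_y^{-1}$, where $O$ is a linear isometry close to parallel transport with $Ov=v'$.

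\begin{lemma}\label{l:usc}
We have $\cR(\lambda v)=\lambda\cR(v)$ for $\lambda>0$, and $\cR(v)\leq\cR(\dot\gamma_v(t))$ for $t\geq0$. On pairs $(g,v)$ with $v\neq0$, the function $\cR$ is upper semicontinuous, where metrics carry the $C^1$ topology. In particular $\cR(N)<2$ if $\cR(v)<2$ for each unit vector, and $\mathcal F$ is $C^1$-open.
\end{lemma}

\begin{proof}
For the first claim, change the speed of the hairpin. For the second, go out and back along $\gamma_v$. For the third, move a fixed hairpin at $v$ to a nearby base point by a diffeomorphism close to the identity. Its cost depends continuously on the diffeomorphism, the vector, the metric and the Christoffel symbols. The last claims follow by compactness of the unit tangent bundle.
\end{proof}

\begin{lemma}\label{l:chord}
Let $N$ be simply connected, let $|v|=1$ and $\cR(v)=2$, and put $\gamma=\gamma_v$.
\begin{enumerate}
\item Every unit speed geodesic $\omega:[0,l]\to N$ from $\gamma(t_1)$ to $\gamma(t_2)$, with $t_1,t_2\geq0$, satisfies
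$\langle\dot\gamma(t_1),\dot\omega(0)\rangle\leq\langle\dot\gamma(t_2),\dot\omega(l)\rangle$.
\item For each $s>0$ the function $t\mapsto \operatorname{dist}(\gamma(t),\gamma(t+s))$ is nondecreasing on $[0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Follow $\gamma$ to $\gamma(t_1)$, then $\omega$ at speed $\lambda$, and then $\gamma$ backwards. This hairpin has cost
\[
|\dot\gamma(t_1)-\lambda\dot\omega(0)|+|\dot\gamma(t_2)+\lambda\dot\omega(l)|\, .
\]
The expression is at least $2$ for $\lambda>0$ and equals $2$ at $\lambda=0$. Differentiating there gives (1). The function in (2) is Lipschitz. Wherever it is positive and differentiable, its derivative is the first variation of length of a minimizing geodesic, which is nonnegative by (1).
\end{proof}

\subsection{Results from the Literature}\label{ss:lit}

The proofs of Theorem \ref{t:main} and Theorem \ref{t:generic}(1) are elementary. For the remaining statements we use the following facts.

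\begin{enumerate}
\item[(F1)] For a $C^\infty$-dense set of metrics on a closed manifold, all closed geodesics are nondegenerate \cite{An}.
\item[(F2)] If $V$ is a closed submanifold of a closed Riemannian manifold $N$ and $\pi_2(N,V)\neq0$, then some nonconstant geodesic meets $V$ orthogonally at both ends \cite{Gr}.
\item[(F3)] Let $U$ be a smooth harmonic map heat flow on $B_2\times[-1,0)\subseteq\R^\ell\times\R$ with $\sup_t\int_{B_2}|\nabla U|^2<\infty$. Then $r^{2-\ell}\int_{B_r(x)}|\nabla U(\cdot,t)|^2$ is bounded for $x\in B_1$, $r\leq\frac12$ and $t\geq-\frac12$. This follows from the local form of Struwe's monotonicity formula \cite{St,CS}.
\item[(F4)] If $w$ has bounded mean oscillation on parabolic cylinders, then $e^{\kappa w}$ is integrable for some $\kappa>0$. Further, for every $\kappa>0$, a smooth nonnegative subsolution $z$ of the heat equation is bounded at the top center of a cylinder by $C(\ell,\kappa)$ times its $L^\kappa$ average on that cylinder. These are the parabolic John--Nirenberg and mean value inequalities; see \cite{Mo,Lb}.
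\end{enumerate}

\section{The Absorbing Block Theorem}\label{s:block}

In this section we convert hairpins into maps.

\begin{theorem}[Absorbing Blocks]\label{t:block}
Let $n\geq3$ and $\cR(N)<2\theta$. Then there exist $R,\Lambda<\infty$, with $G\leq t_0$ outside $B_{R/2}$, such that for each unit vector $v\in T_yN$ there is a smooth map $b_v:\R^n\to N$ with
\begin{enumerate}
\item $b_v(x)=\exp_y(G(x)v)$ for $|x|\geq R/2$,
\item $\int_{\R^n}|\tau(b_v)|<\theta$,
\item $\|b_v\|_{C^3}\leq\Lambda$.
\end{enumerate}
\end{theorem}

\subsection{The Two-Valued Potential of a Disc}

Write $x=(x',x_n)\in\R^{n-1}\times\R$ and $r=|x'|$, and introduce oblate spheroidal coordinates by
\[
r+ix_n=\cosh(\mu+i\nu)\, ,\qquad \mu\in\R\, ,\quad |\nu|\leq\pi/2\, .
\]
A point $x$ determines $(\mu,\nu)$ up to a common sign. The two branches are smooth away from the axis $\{r=0\}$ and from the sphere $\{r=1,\,x_n=0\}$, where $\mu=\nu=0$. Near the axis, $\mu$ is smooth on the branch with $\nu>0$. We use $\{\nu>0\}$ as a fundamental domain.

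The coordinates are conformal on the half plane, and $r=\cosh\mu\cos\nu$. Hence a map $b$ which depends only on $(\mu,\nu)$ satisfies
\begin{equation}\label{e:reduced}
\int|\tau(b)|\,dx=|S^{n-2}|\int_{\{\nu>0\}}\big|\tau_2(b)+(n-2)\,db(\nabla_2\log r)\big|\,r^{n-2}\,d\mu\, d\nu\, ,
\end{equation}
where $\tau_2$ and $\nabla_2$ refer to the flat metric $d\mu^2+d\nu^2$. The odd, bounded function
\[
h(\mu)\equiv\int_0^\mu\cosh^{2-n}t\,dt
\]
is harmonic on each branch, since $r^{n-2}h'=\cos^{n-2}\nu$ does not depend on $\mu$. Its flux through a level set in $\{\nu>0\}$ is
\begin{equation}\label{e:flux}
|S^{n-2}|\int_0^{\pi/2}\cos^{n-2}\nu\,d\nu=\frac\sigma2\, .
\end{equation}
The single-valued function $h(\infty)-|h|$ is harmonic for $|x|>1$ and tends to zero at infinity. Each of its level sets consists of the two pieces $\{\mu=\pm\mu_0\}$, so its total flux is $\sigma$. Therefore
\begin{equation}\label{e:asymp}
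h(\infty)-|h|=\sigma G+O(|x|^{1-n})\, ,
\end{equation}
with the corresponding estimates on derivatives.

\subsection{Proof of Theorem \ref{t:block}}

It is enough to construct a map $b$ satisfying (1) and (2) for a single $v$, with $R$ depending on $v$. Indeed, enlarge $R$ so that $G\leq t_0$ outside $B_{R/2}$. For $v'$ near $v$, the map $\Psi\circ b$ with $\Psi$ as in \eqref{e:Psi} then satisfies (1) and (2) for $v'$, with a uniform $C^3$ bound. We conclude by compactness of the unit tangent bundle. So fix $v$ and put $\gamma=\gamma_v$.

\medskip\noindent\textbf{Hairpins with long tails.}
Choose $T_i\to\infty$ such that $\dot\gamma(T_i)$ converges to some $v_\infty$. Take a hairpin $c:[-L,L]\to N$ at $v_\infty$ of cost less than $2\theta$, and extend it by $c(s)=\gamma_{v_\infty}(L-|s|)$ for $|s|\geq L$. When we round off the corners by mollifying in charts, the total acceleration converges to the cost. We may therefore assume that $c$ is smooth, that the formula for $c$ holds for $|s|\geq L+t_0/2$, and that $\int|\nabla_{\dot c}\dot c|<2\theta_1$ for some $\theta_1<\theta$.

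Put $S=L+t_0$. Since $c(s)=c(-s)$ for $|s|\geq L+t_0/2$, the formula
\[
\Phi(s,t)=c(s\operatorname{sign}t)
\]
defines a smooth even map on a neighborhood of $\R^2\setminus(-S,S)^2$, where we set $\operatorname{sign}0=1$. Under $z\mapsto z^2$ it descends to the complement of a disc in the plane. Its boundary loop there is $c|_{[-S,S]}$, which is null-homotopic. Thus $\Phi$ extends to a smooth even map $\R^2\to N$ which is constant near the origin.

Let $\Psi_i$ be the diffeomorphism \eqref{e:Psi} for the pair $v_\infty,\dot\gamma(T_i)$, and put $H_i=T_i+L$. Define
\[
c_i=\Psi_i\circ c\, ,\quad \Phi_i=\Psi_i\circ\Phi\quad\text{for }|s|\leq S\, ,\qquad
c_i(s)=\Phi_i(s,t)=\gamma(H_i-|s|)\quad\text{for }|s|\geq S\, .
\]
These maps are smooth, the $\Phi_i$ are even and bounded in $C^2$ uniformly in $i$, and $\int|\nabla_{\dot c_i}\dot c_i|<2\theta_1$ for large $i$.

\medskip\noindent\textbf{The map and its tension.}
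Let $\alpha=H_i/h(\infty)$, which tends to infinity with $i$, and set
\[
b(x)=\Phi_i\big(\alpha h(\mu),\alpha\nu\big)\, .
\]
This is well defined because $\Phi_i$ is even. It is constant near the branching sphere, and for large $i$ it depends only on $\mu$ near the axis. Hence it is smooth on $\R^n$.

The set $\{|\alpha h|\leq S,\ |\alpha\nu|\leq S\}$ has area $O(\alpha^{-2})$ in the $(\mu,\nu)$ plane, and the integrand in \eqref{e:reduced} is $O(\alpha^2)$ there. Its contribution is thus bounded independently of $i$. On the rest of $\{\nu>0\}$ we have $b=c_i(\alpha h)$. By \eqref{e:chain} and \eqref{e:flux},
\begin{equation}\label{e:blocktension}
\int_{\R^n}|\tau(b)|\leq C+\frac\sigma2\int_\R|\nabla_{\dot c_i}\dot c_i|(\alpha h)\;\alpha^2h'\,d\mu\leq C+\alpha\sigma\theta_1\, .
\end{equation}
Fix $i$ so large that the right side is less than $\alpha\sigma\theta$.

\medskip\noindent\textbf{Normalization.}
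Near infinity $b=\gamma\circ\phi$, where $\phi=\alpha(h(\infty)-|h|)$. Interpolate between $\phi$ and $\alpha\sigma G$ on $B_{2R_1}\setminus B_{R_1}$. By \eqref{e:chain} and \eqref{e:asymp} this adds $O(\alpha/R_1)$ to the total tension. For large $R_1$ we obtain a map which equals $\gamma(\alpha\sigma G)$ near infinity and has total tension less than $\alpha\sigma\theta$. Composing with $x\mapsto\lambda x$, where $\lambda^{n-2}=\alpha\sigma$, gives (1) and (2). \qed

\section{The Inductive Cell Lemma}\label{s:cell}

Assume now that $\cR(N)<2$, and fix $\theta<1$ and blocks $b_v$ as in Theorem \ref{t:block}. We will keep track of the tension by assigning to each cube a number which bounds it from above.

\begin{definition}
Let $f$ be smooth on a closed cube $Q$ of side $l$. We call $(Q,m)$ an \emph{$\eta$-cell} for $f$ if $0<m\leq\eta\, l^{n-2}$ and if on $Q$ we have
\[
l^i|\nabla^if|\leq\eta\ \ (i=1,2,3)\, ,\qquad |\tau(f)|\leq m\,l^{-n}\, ,\qquad l\,|\nabla\tau(f)|\leq\eta\, m\,l^{-n}\, .
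\]
\end{definition}

Here $f$ and $\tau(f)$ are differentiated as maps into $\R^K$. Note that $\int_Q|\tau(f)|\leq m$.

\begin{lemma}[Cell Lemma]\label{l:cell}
There exist $\eta,d_0>0$, $\beta\in(0,1/n)$, $\vartheta<1$ and $C$, depending only on $n$ and $N$, with $\sqrt n\,\eta\leq d_0/4$ and the following property. Let $(Q,m)$ be an $\eta$-cell for $f$. Then there is a smooth map $f':Q\to N$, equal to $f$ near $\partial Q$, and a finite partition of $Q$ into $\eta$-cells $(Q',m')$ for $f'$, each of at most half the side of $Q$, such that
\begin{enumerate}
\item $\sum m'\leq\vartheta m$ and $\sum (m')^{1-\beta}\leq\vartheta m^{1-\beta}$,
\item $\int_Q|\nabla(f'-f)|^2\leq Cm$ and $\int_Q|\nabla(f'-f)|^p\leq Cm^{1-\beta}$, where $p=2+(n-2)\beta$,
\item $\operatorname{diam}f'(Q)\geq d_0$.
\end{enumerate}
\end{lemma}

The statement is invariant under scaling if $m$ is scaled like $l^{n-2}$, so we take $Q$ to be a unit cube. Put $\varepsilon=(1-\theta)/20$. Fix finitely many disjoint closed balls $B_j=\overline B_{r_j}(x_j)$ in the interior of $Q$ with $|Q\setminus\bigcup B_j|\leq\varepsilon$. Fix also a smooth radial function $\zeta\geq0$, compactly supported in the punctured unit ball, with
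\[
\int\zeta=1\, ,\qquad \int_{\{|x|<1\}}\big|\zeta-\omega_n^{-1}\big|\leq\varepsilon\, ,
\]
where $\omega_n$ is the volume of the unit ball. The function $W=G-G*\zeta$ satisfies $\Delta W=\zeta-\delta_0$ and $0\leq W\leq G$. It vanishes near the unit sphere, and equals $G-c_0$ near the origin for some constant $c_0$. In the next two subsections, $C$ depends on these choices but not on $\eta$ or $m$.

\subsection{Inserting the Blocks}

Outside the balls we put $f'=f$. Consider one ball $B_j$, and translate so that $x_j=0$. Let $y=f(0)$ and $\tau_j=\tau(f)(0)$, and choose a unit vector $v\in T_yN$ with $\tau_j=-|\tau_j|v$. Define
\[
a=|B_j|\big(|\tau_j|+\varepsilon m\big)\, ,\qquad q=q_j=a^{1/(n-2)}\, ,\qquad w(x)=a\,r_j^{2-n}W(x/r_j)\, .
\]
Then $C^{-1}m\leq a\leq Cm\leq C\eta$. With $r=|x|$ we have
\begin{equation}\label{e:w}
|\nabla^iw|\leq Cm\,r^{2-n-i}\qquad(0\leq i\leq3)\, .
\end{equation}
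If $\eta$ is small, then $w=G(x/q)-c_0ar_j^{2-n}$ for $r\leq3Rq$.

Write $F=\exp_y^{-1}\circ f$, so that $|F|\leq C\eta r$ and $|\nabla^iF|\leq C\eta$ for $1\leq i\leq 3$. Fix a smooth function $\chi$ which vanishes near $1$ and equals $1$ near $2$. For $r\leq Rq$ we set $f'(x)=b_v(x/q)$. On the rest of $B_j$ we set $f'=\exp_y\circ F'$, where
\begin{equation}\label{e:glue}
F'=\begin{cases}
G(x/q)\,v+\chi\big(\tfrac r{Rq}\big)\big(F-c_0ar_j^{2-n}v\big)&\text{if }Rq\leq r\leq2Rq\, ,\\[2pt]
F+wv&\text{if }2Rq\leq r\leq r_j\, .
\end{cases}
\end{equation}
For small $\eta$ we have $|F'|\leq2t_0$. The map $f'$ is smooth and agrees with $f$ near $\partial B_j$.

The image of $f'$ contains the geodesic segment $b_v(B_R\setminus B_{R/2})$, whose length is a fixed number in $(0,t_0)$. This gives (3), with $d_0$ independent of $\eta$. Further,
\[
|\nabla(f'-f)|\leq Cq^{n-2}\max(r,q)^{1-n}\quad\text{on }B_j\, .
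\]
Hence $\int_{B_j}|\nabla(f'-f)|^p\leq C(p)q^{n-p}$ for every $p\geq2$. Since $q^{n-2}$ is comparable to $m$ and $n-p=(n-2)(1-\beta)$, this will give (2) once $\beta$ is chosen.

\subsection{Estimating the Tension}

On $\{r\leq Rq\}$ the total tension is at most $\theta a$, by scaling.

On $\{Rq\leq r\leq2Rq\}$, after rescaling by $q$, the map $F'$ is within $C\eta$ in $C^3$ of $Gv$, which has zero tension. Thus $|\tau(f')|\leq C\eta q^{-2}$ there, and this region contributes at most $C\eta m$.

On $\{r\geq2Rq\}$, formula \eqref{e:chart} gives $\hat\tau(F')=\hat\tau(F)+(\Delta w)v+E$, where
\[
E=(\Gamma_{F'}-\Gamma_F)(\nabla F,\nabla F)+2\,\Gamma_{F'}(\nabla w\cdot\nabla F,v)+|\nabla w|^2\,\Gamma_{F+wv}(v,v)\, .
\]
The last term is the dangerous one, because $\int|\nabla w|^2$ is of order $m$. However, by \eqref{e:radial} the factor $\Gamma_{F+wv}(v,v)$ vanishes when $F=0$. So it is bounded by $C|F|\leq C\eta r$, and its gradient by $C(|\nabla F|+|F||\nabla w|)\leq C\eta$. Using \eqref{e:w} and $r|\nabla w|\leq C$, we obtain
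\begin{equation}\label{e:E}
|E|+r|\nabla E|\leq C\eta\, m\,r^{1-n}\, .
\end{equation}
For the main terms we have $|\hat\tau(F)-\tau_j|+|\nabla\hat\tau(F)|\leq C\eta m$, while the choice of $\zeta$ and $a$ gives
\[
\int_{B_j\setminus\{0\}}|\tau_j+(\Delta w)v|\leq\varepsilon a+\varepsilon m|B_j|\leq3\varepsilon m|B_j|\, .
\]
Now $|\tau(f')|\leq2|\hat\tau(F')|$ and $a\leq(1+\varepsilon)m|B_j|$. Summing over $j$ and adding the complement of the balls, we find
\begin{equation}\label{e:total}
\int_Q|\tau(f')|\leq\big(\theta(1+\varepsilon)+6\varepsilon+\varepsilon+C\eta\big)m\leq(\theta+9\varepsilon)m\, ,
\end{equation}
provided $\eta$ is small. We fix such an $\eta$, with $\sqrt n\,\eta\leq d_0/4$.

We also record the pointwise bounds. Define
\[
s(x)=\min_j\max(|x-x_j|,q_j)\, ,\qquad Z=m\,s^{1-n}+\sum_jq_j^{-2}\,\mathbf 1_{\{|x-x_j|\leq 2Rq_j\}}\, .
\]
The function $s$ is $1$-Lipschitz, and $Z\leq Cs^{-2}$. By Theorem \ref{t:block}(3), \eqref{e:w}, \eqref{e:glue} and \eqref{e:E}, we have on $Q$
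\begin{equation}\label{e:pointwise}
s^i|\nabla^if'|\leq C\ \ (i=1,2,3)\, ,\qquad|\tau(f')|+s|\nabla\tau(f')|\leq CZ\, .
\end{equation}

\subsection{The New Cells}

Let $\delta>0$ be small; for the moment $C$ is independent of $\delta$. Partition $Q$ into the maximal dyadic cubes $Q'$ whose side satisfies $l'\leq\delta\inf_{Q'}s$. There are finitely many of them, $l'\leq\frac12$, and $l'\geq\frac\delta4\sup_{Q'}s$. Set
\[
m'=(l')^n\Big(\sup_{Q'}|\tau(f')|+\sqrt\delta\,\sup_{Q'}Z\Big)\, .
\]
By \eqref{e:pointwise}, on $Q'$ we have
\[
(l')^i|\nabla^if'|\leq C\delta\, ,\qquad l'|\nabla\tau(f')|\leq C\sqrt\delta\;m'(l')^{-n}\, ,\qquad m'\leq C\delta^2(l')^{n-2}\, .
\]
So each $(Q',m')$ is an $\eta$-cell for $f'$ if $\delta$ is small.

The oscillation of $|\tau(f')|$ on $Q'$ is at most $C\delta\sup_{Q'}Z$, and $\sum(l')^n\sup_{Q'}Z\leq Cm$. Hence \eqref{e:total} gives
\begin{equation}\label{e:sum1}
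\sum m'\leq(\theta+9\varepsilon+C\sqrt\delta)\,m\leq\frac{1+\theta}2\,m
\end{equation}
for small $\delta$, which we now fix.

The number of cubes meeting one of the cores $\{|x-x_j|\leq2Rq_j\}$ is bounded independently of $m$, and these have $m'\leq m$. Among the other cubes, for each $k$ only boundedly many have side $2^{-k}$, and these satisfy $m'\leq C2^{-k}m$. Therefore $\sum(m'/m)^{1/2}\leq C_1(n,N)$. By H\"older's inequality and \eqref{e:sum1},
\[
\sum\Big(\frac{m'}m\Big)^{1-\beta}\leq\Big(\frac{1+\theta}2\Big)^{1-2\beta}C_1^{2\beta}\, .
\]
For small $\beta$ this is at most $\vartheta\equiv(3+\theta)/4$. This proves (1) and completes the proof of Lemma \ref{l:cell}. \qed

\section{Proof of the Main Theorem for Weakly Harmonic Maps}\label{s:main}

We now prove Theorem \ref{t:main}, with $p$ as in Lemma \ref{l:cell}.

\medskip\noindent\textbf{The initial cells.}
Let $\epsilon_1>0$. Take a Whitney decomposition of $B_1$, and subdivide its large cubes so that all sides are at most $l_0$. To a cube $Q$ of side $l$ assign
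\[
m=l^n\big(\sup_Q|\tau(f_0)|+\epsilon_1\big)\, .
\]
If $l_0$ is small, depending on $f_0$ and $\epsilon_1$, these are $\eta$-cells for $f_0$ and
\[
M\equiv\sum m\leq\int_{B_1}|\tau(f_0)|+2\omega_n\epsilon_1\, .
\]
There are $O(2^{k(n-1)})$ cubes of side $2^{-k}$ as $k\to\infty$. Since $n\beta<1$, we also have $M_\beta\equiv\sum m^{1-\beta}<\infty$.

\medskip\noindent\textbf{Convergence.}
Apply Lemma \ref{l:cell} in every cell, and repeat. We obtain maps $f_k$, smooth in the open ball, and nested locally finite partitions $\mathcal P_k$ into $\eta$-cells for $f_k$. They satisfy
\[
\int|\tau(f_k)|\leq\vartheta^kM\, ,\quad\int|\nabla(f_{k+1}-f_k)|^2\leq C\vartheta^kM\, ,\quad\int|\nabla(f_{k+1}-f_k)|^p\leq C\vartheta^kM_\beta\, .
\]
Each $f_{k+1}-f_k$ vanishes near the boundaries of the cubes of $\mathcal P_k$. Thus $f_k$ converges in $f_0+W^{1,p}_0$ to a map $f$ with values in $N$, and
\begin{equation}\label{e:trace}
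f-f_k\in W_0^{1,p}(Q)\qquad\text{for all }Q\in\mathcal P_k\, .
\end{equation}
Strong convergence in $W^{1,2}$ lets us pass to the limit in \eqref{e:tension}, so $f$ is weakly harmonic.

Summing a geometric series gives $\int|\nabla(f-f_0)|^2\leq CM$. By \eqref{e:trace} with $k=0$ and the Poincar\'e inequality, $\int|f-f_0|^2\leq Cl_0^2M$. We obtain \eqref{e:main} by choosing first $\epsilon_1$ and then $l_0$ small.

\medskip\noindent\textbf{Discontinuity.}
Every nonempty open subset of $B_1$ contains a cube $Q\in\mathcal P_k$ for some $k$. By Lemma \ref{l:cell}(3) we have $\operatorname{diam}f_{k+1}(Q)\geq d_0$, while $f_{k+1}$ oscillates by at most $\sqrt n\,\eta\leq d_0/4$ on each cube of $\mathcal P_{k+1}$. So there are cubes $Q',Q''\subseteq Q$ in $\mathcal P_{k+1}$ such that $f_{k+1}(Q')$ and $f_{k+1}(Q'')$ are at distance at least $d_0/2$.

The trace of a Sobolev map takes its values in the essential range of the map. By \eqref{e:trace}, the essential range of $f$ on $Q$ therefore meets both $f_{k+1}(Q')$ and $f_{k+1}(Q'')$. Thus $f$ has essential oscillation at least $d_0/2$ on every nonempty open set, and $\Sing(f)=B_1$. \qed

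\section{Proof of the Main Theorems on Target Metrics}\label{s:targets}

Our perturbations will all have the following form. Let $\omega$ be an embedded unit speed arc, with curvature vector $k=\nabla_{\dot\omega}\dot\omega$. Let $0\leq\chi\leq1$ be a cutoff supported in its interior, and let $\psi$ be a fixed cutoff equal to $1$ near $0$. In Fermi coordinates $(t,z)$ along $\omega$ put
\begin{equation}\label{e:conformal}
\phi_\lambda(t,z)=\chi(t)\,\langle k(t),z\rangle\,\psi(|z|/\lambda)\, .
\end{equation}
Along $\omega$ we have $\phi_\lambda=0$ and $\nabla\phi_\lambda=\chi k$. In the metric $e^{2\phi_\lambda}g$ the arc therefore still has unit speed, and its acceleration is $(1-\chi)k$. As $\lambda\to0$ we have
\begin{equation}\label{e:conformal2}
|\phi_\lambda|=O(\lambda)\, ,\qquad |\nabla\phi_\lambda|\leq C(\psi)\sup|k|+O(\lambda)\, .
\end{equation}

\subsection{Proof of Theorem \ref{t:generic}(1)}

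Openness was proved in Lemma \ref{l:usc}. To prove density, fix a metric $g$ and $\delta>0$, and let $l$ be one tenth of the injectivity radius.

For each unit vector $v$ there is an embedded unit speed arc $\omega_v$ from $\gamma_v(l)$ to $\gamma_v(2l)$, with curvature less than $\delta$, whose initial velocity is $\dot\gamma_v(l)$ and whose final velocity $e$ differs from $\dot\gamma_v(2l)$. Indeed, take a normal graph over $\gamma_v|_{[l,2l]}$ whose height is a small multiple of $(t-l)^2(2l-t)$.

For a unit vector $v'\in T_{y'}N$ near $v$, consider the following hairpin at $v'$. It follows the minimizing geodesic from $y'$ to $\gamma_v(l)$, then $\omega_v$, and then the minimizing geodesic back to $y'$, all at unit speed. We call the two geodesics its legs. Let $J_v(v')$ be its cost without the term $\int_{\omega_v}|k|$. This is continuous in $v'$, and
\[
J_v(v)=|e+\dot\gamma_v(2l)|<2\, .
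\]
By compactness there are finitely many such arcs $\omega_i$ and some $\kappa>0$ such that each unit vector $v'$ satisfies $J_i(v')<2-3\kappa$ for some $i$.

This persists under $C^2$-small perturbations of the arcs with fixed endpoints. So we may put the arcs in general position, and then each meets the others in a closed countable set. Choose a cutoff $\chi_i$ on $\omega_i$ whose support avoids the other arcs and the zeros of $k_i$, and such that $\int(1-\chi_i)|k_i|<\kappa$. Let $\phi_\lambda$ be the sum of the corresponding functions \eqref{e:conformal}, and put $g_\lambda=e^{2\phi_\lambda}g$. By \eqref{e:conformal2} we have $\|g_\lambda-g\|_{C^1}\leq C\delta$ for small $\lambda$.

Let us measure the same hairpins in $g_\lambda$. The jump terms change by $O(\lambda)$, and the arc $\omega_i$ contributes less than $\kappa$. The legs have bounded acceleration, which vanishes outside $\operatorname{supp}\phi_\lambda$.

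We claim that the time a leg spends in $\operatorname{supp}\phi_\lambda$ tends to zero with $\lambda$, uniformly over all legs. If not, a limit of legs would be a $g$-geodesic which spends positive time in $\operatorname{supp}\chi_i\subseteq\omega_i$ for some $i$. At an accumulation point of the intersection it would have second order contact with $\omega_i$. This is impossible, since $k_i\neq0$ there.

Thus for small $\lambda$ we have $\cR_{g_\lambda}(v')<2-\kappa<2|v'|_{g_\lambda}$ for all $g$-unit vectors $v'$. Hence $g_\lambda\in\mathcal F$. \qed

\subsection{Proof of Theorem \ref{t:LW}}

Scale $g_0$ so that its curvature is at most $-1$. On the universal cover $\tilde N$ fix a point $o$ and put $\rho=\cosh\operatorname{dist}_{g_0}(\cdot,o)$. By Hessian comparison, $\nabla^2_{g_0}\rho\geq\rho\,g_0$ and $|d\rho|\leq\rho$. The Hessians of $\rho$ in two metrics differ by $d\rho$ applied to the difference of the connections. So every $g$ which is $C^1$-close enough to $g_0$ satisfies
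\begin{equation}\label{e:convex}
\nabla^2_g\rho\geq\tfrac12\rho\,g\, ,\qquad|\nabla\log\rho|+|\nabla^2_g\log\rho|\leq C\, ,
\end{equation}
where the upper bound uses the lower bound on the curvature of $g_0$. Real analytic metrics are $C^1$-dense, so by Theorem \ref{t:generic}(1) we may choose such a $g$ to be real analytic and in $\mathcal F$. Then (1) holds, and (3) is Theorem \ref{t:main} with $f_0$ constant. It remains to prove (2).

\medskip\noindent\textbf{Harmonic spheres.}
This is Gordon's argument \cite{Go}. A harmonic map $u:S^\ell\to N$ with $\ell\geq2$ has a lift $\tilde u$, and $\Delta(\rho\circ\tilde u)\geq\frac12|\nabla u|^2$. Integrating shows that $u$ is constant.

\medskip\noindent\textbf{Quasi-harmonic spheres.}
Li and Zhu \cite{LZ} exclude these when the convex function has polynomial growth. Ours grows exponentially, so we give a proof. Its first step is a known energy growth estimate, compare \cite{LW,LZ}.

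Let $u$ satisfy \eqref{e:quasi}, and put $E(R)=\int_{B_R}|\nabla u|^2$ and $P(R)=\int_{B_R}|x\cdot\nabla u|^2$. Set
\[
Y(R)=R\int_{\partial B_R}\big(|\nabla u|^2-2|\partial_ru|^2\big)=RE'(R)-\frac2RP'(R)\, .
\]
The stress tensor $|\nabla u|^2I-2\nabla u\otimes\nabla u$ has divergence $-2\langle\tau(u),\nabla u\rangle$. Testing it with $x$ and with $e^{-|x|^2/4}x$ gives
\[
Y=(\ell-2)E-P\, ,\qquad e^{-R^2/4}\,Y(R)=\int_{B_R}\Big(\ell-2-\frac{|x|^2}2\Big)|\nabla u|^2e^{-|x|^2/4}\, .
\]
The function $e^{-R^2/4}Y$ is nonincreasing for large $R$, and is integrable against $dR/R$ by \eqref{e:quasi}. So for large $R$ it is nonnegative, that is, $P\leq(\ell-2)E$. The first identity also shows that $\Theta=R^{2-\ell}E$ satisfies $\Theta'\leq2R^{-\ell}P'$. Integrating by parts from a large $R_0$,
\[
\Theta(R)\leq\Theta(R_0)+CR^{-2}\Theta(R)+C\int_{R_0}^R\Theta(t)\,t^{-3}dt\, .
\]
By Gronwall's inequality $\Theta$ is bounded.

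It follows that the smooth heat flow $U(x,t)=\tilde u(x/\sqrt{-t})$ has bounded energy on $B_2$ for $-1\leq t<0$, so that (F3) applies. By \eqref{e:convex}, the function $w=\log\rho(U)$ satisfies
\[
|\nabla w|\leq C|\nabla U|\, ,\qquad|(\partial_t-\Delta)w|\leq C|\nabla U|^2\, .
\]
The first bound and (F3) control the mean oscillation of $w$ on each ball $B_r(x)$ at a fixed time. The two bounds together show that a smoothly weighted mean of $w$ over $B_r(x)$ changes by at most $C$ in time $r^2$. Thus $w$ has bounded parabolic mean oscillation in $B_1\times(-\frac12,0)$.

By (F4), some positive power of $\rho(U)$ is integrable on $B_{1/2}\times(-\frac14,0)$. Since $\rho(U)$ is a smooth subsolution of the heat equation, (F4) then shows that it is bounded on $B_{1/4}\times(-\frac1{16},0)$. This says that $\rho\circ\tilde u$ is bounded on $\R^\ell$. Finally,
\[
\operatorname{div}\big(e^{-|x|^2/4}\nabla(\rho\circ\tilde u)\big)\geq\tfrac12e^{-|x|^2/4}|\nabla u|^2\, ,
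\]
and the vector field on the left is now integrable. Integrating against cutoffs which exhaust $\R^\ell$ shows that $u$ is constant. \qed

\subsection{Proof of Theorem \ref{t:generic}(2)}

Let $N$ be simply connected. We first find the obstructions to $\cR(N)<2$.

\begin{lemma}\label{l:alternative}
If $\cR(N,g)=2$, then one of the following holds.
\begin{enumerate}
\item[(a)] Some unit vector $v$ with $\cR(v)=2$ is tangent to a closed geodesic.
\item[(b)] Some geodesic $\gamma$ carries a Jacobi field $J$ with $|J|\equiv1$ and $J(0)\perp\dot\gamma(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a unit vector $v$ with $\cR(v)=2$, and let $\gamma$ be a limit of $\gamma_v(T_i+\cdot)$ with $T_i\to\infty$. By Lemma \ref{l:usc} we have $\cR(\dot\gamma(0))=2$. By Lemma \ref{l:chord}(2), the distance $D(s)=\operatorname{dist}(\gamma(t),\gamma(t+s))$ does not depend on $t$. If $D(s)=0$ for some $s>0$, then (a) holds.

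Otherwise, compactness of $N$ gives $s_i\to\infty$ with $0<D(s_i)\to0$. Since $D(s)\geq|s-s_i|-D(s_i)$ for $|s-s_i|\leq t_0$, we may take the $s_i$ to be local minima of $D$. Write $\gamma(t+s_i)=\exp_{\gamma(t)}(D(s_i)J_i(t))$, so that $|J_i|\equiv1$. Both curves are geodesics, so a subsequence of the $J_i$ converges to a Jacobi field $J$. The first variation formula at the minimum $s_i$ gives $J(0)\perp\dot\gamma(0)$.
\end{proof}

By Baire's theorem it suffices to show that each alternative occurs only for a meager set of metrics.

\medskip\noindent\textbf{Alternative (a).}
Let $\mathcal U_T$ be the set of metrics for which $\cR<2$ on all unit vectors tangent to closed geodesics of length at most $T$. It is open by Lemma \ref{l:usc}. To show it is dense, start from a metric as in (F1). It has finitely many oriented closed geodesics of length at most $T$. They persist under small perturbations, and no others of length at most $T$ appear. Since $\cR$ is upper semicontinuous and constant along a closed orbit, we can treat them one at a time.

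So let $\gamma$ be a closed geodesic with $\cR(\dot\gamma)=2$. The functions in Lemma \ref{l:chord}(2) are periodic, hence constant, and so the image of $\gamma$ is an embedded circle $V$. As $N$ is simply connected, $\pi_2(N,V)\neq0$. Let $\omega$ be the geodesic given by (F2), starting at $\gamma(0)$. If it runs around a closed geodesic more than once, remove full turns. Then some small ball $B$ is disjoint from $V$ and meets $\omega$ in a single arc, traversed once.

For small $a>0$ define a curve $\omega_a$ as follows. It starts as the geodesic with initial velocity $\cos a\;\dot\omega(0)+\sin a\;\dot\gamma(0)$, is joined smoothly to $\omega$ inside $\frac12B$, and ends as $\omega$. Its curvature is supported in $\frac12B$ and tends to zero smoothly with $a$. Apply \eqref{e:conformal} inside $B$, with $\lambda$ fixed and $\chi=1$ on the support of the curvature. We obtain metrics converging to $g$ in $C^\infty$ for which both $\gamma$ and $\omega_a$ are geodesics. The inequality of Lemma \ref{l:chord}(1) would read $\sin a\leq0$. Hence $\cR(\dot\gamma)<2$ in these metrics, and $\mathcal U_T$ is dense.

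\medskip\noindent\textbf{Alternative (b).}
Fix $v,J_0,J_1\in T_yN$ with $v,J_0$ linearly independent, and let $J$ be the Jacobi field along $\gamma_v$ with initial data $J_0,J_1$. By the Jacobi equation, for each $k\geq0$,
\begin{equation}\label{e:jets}
\frac{d^{k+2}}{dt^{k+2}}|J|^2(0)=-2\big\langle(\nabla_v^k\mathrm{Rm})(J_0,v)v,J_0\big\rangle+\ldots\, ,
\end{equation}
where the omitted terms involve only the $(k+1)$-jet of $g$ at $y$. Choose coordinates centered at $y$ with $v=\partial_1$ and $J_0=\partial_2$. Adding $t\,(y^1)^{k+2}dy^2\otimes dy^2$ to $g$ leaves this jet unchanged, and changes \eqref{e:jets} by a nonzero multiple of $t$.

The vanishing of \eqref{e:jets} for $k=0,\ldots,4d$ therefore imposes $4d+1$ independent conditions. Since $(v,J_0,J_1)$ has $3d$ parameters, the $(4d+2)$-jets for which some choice satisfies all of them form a semialgebraic set of codimension greater than $d$. By Thom's transversality theorem, the jets of a generic metric avoid this set at every point. This excludes (b) and completes the proof. \qed

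\section{Sharpness of the Results}\label{s:sharp}

\subsection{The Dimension and the Exponent}

Theorem \ref{t:main} is false for $n=2$, by \cite{He}. It is also false with $p=3$. Indeed, a weakly harmonic map with $\nabla f\in L^3$ lies in $W^{2,3/2}_{loc}$. One may then multiply the equation by $\nabla f$ and find that $f$ is stationary, so that $\mathcal H^{n-2}(\Sing f)=0$. For the targets of Theorem \ref{t:LW}, the infimum of the exponents $p$ for which all $W^{1,p}$ weakly harmonic maps are smooth therefore lies in $(2,3]$. We have not determined it.

\subsection{The Topology on Metrics}

Suppose $N$ has nonpositive curvature, and let $f:B_1\to N$ be weakly harmonic. It has a $W^{1,2}$ lift $\tilde f$ by \cite{BC}. The function $(1+\operatorname{dist}(\cdot,o)^2)^{1/2}$ on $\tilde N$ is convex, with bounded gradient and Hessian. Its composition with $\tilde f$ is thus weakly subharmonic, and so locally bounded. By \cite{HKW}, $f$ is smooth.

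Negative curvature is a $C^2$-open condition. Hence $C^1$ cannot be replaced by $C^2$ in Theorem \ref{t:LW} or in Theorem \ref{t:generic}(1), and Theorem \ref{t:generic}(2) needs some topological hypothesis.

\subsection{Targets with Symmetries}

Let $X\neq0$ be a Killing field on $N$, scaled so that $\max|X|=|X(y)|=1$. Along any curve we have $\frac d{dt}\langle X,\dot c\rangle=\langle X,\nabla_{\dot c}\dot c\rangle$, so every hairpin at $X(y)$ costs at least $2$. Thus $\cR(N)=2$, and $\mathcal F$ need not contain every metric even when $N$ is simply connected. In particular the round sphere is not covered by Theorem \ref{t:main}. In view of \cite{Ri}, the condition $\cR(N)<2$ is sufficient but not necessary for the existence of nowhere continuous weakly harmonic maps.

\end{document}
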